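\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\HH{\mathcal H}
\newcommand\Om{\Omega}
\newcommand\na{\nabla}
\newcommand\p{\partial}
\newcommand\e{\varepsilon}
\newcommand\ls{\lesssim}
\newcommand\gs{\gtrsim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Blow-ups in a biharmonic free boundary problem]{Uniqueness and classification of blow-ups\\ in a biharmonic free boundary problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the minimizers of
$$J[u]=\int_\Om\big(|\Delta u|^2+\chi_{\{u>0\}}\big)$$
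under Navier conditions, in every dimension $n$. Dipierro, Karakhanyan and Valdinoci showed that, at a singular free boundary point, either $u$ grows at most quadratically or the free boundary is close to a quadratic cone along a sequence of scales.

We prove that the normalized blow-up is unique at every singular point, and we classify it. Where the growth is quadratic, it is a nonnegative quadratic form of rank at least five. Elsewhere it belongs, up to rotations, to an explicit finite list. When it changes sign, $u$ grows exactly like $r^2\sqrt{|\log r|}$, with an explicit constant. We also prove that the singular set has zero $(n-4)$-dimensional Hausdorff measure, and that every form in the list, with one possible exception, is attained by a minimizer in a suitable dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Mathematical framework}

Let $\Om\subset\R^n$ be a smooth bounded domain and let $u_0\in W^{2,2}(\Om)$. By a \emph{minimizer} we mean a minimizer of
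\begin{equation*}
J[u]=J[u,\Om]:=\int_\Om\big(|\Delta u|^2+\chi_{\{u>0\}}\big)
\quad\text{in}\quad
\big\{u\in W^{2,2}(\Om):\ u-u_0\in W^{1,2}_0(\Om)\big\}.
\end{equation*}
This fourth order analogue of the Alt--Caffarelli problem was introduced by Dipierro, Karakhanyan and Valdinoci \cite{DKV}. Minimizers are of class $C^1$, so the free boundary $\p\{u>0\}$ is a hypersurface away from the singular set
$$\Sigma:=\{x\in\Om\cap\p\{u>0\}:\ \na u(x)=0\}.$$
Our aim is to describe $u$ near an arbitrary point $x_0\in\Sigma$, through the rescalings
$$u_r(x):=\frac{u(x_0+rx)}{r^2}.$$

\subsection{Comparison with earlier work}

The central result of \cite{DKV} is a dichotomy (Theorems 1.7 and 1.11 there). At $x_0\in\Sigma$, either $u_r$ stays bounded, or along some sequence of scales the free boundary approaches the zero set of a quadratic form. This leaves open which forms appear, whether they depend on the sequence, and how fast $u$ grows in the second case. The same paper shows that the free boundary is Lebesgue negligible under a nondegeneracy assumption (Theorem 1.10), and that blow-ups at non-flat points are homogeneous if $n=2$ (Theorem 1.13).

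For $n=2$ and positive data, M\"uller \cite{M22} then proved that $\Sigma$ is empty; see \cite{M24} for the optimal regularity and \cite{M25} for anisotropic operators. We know of no earlier classification or uniqueness theorem for blow-ups when $n\ge3$.

The functional with $\chi_{\{u\ne0\}}$ in place of $\chi_{\{u>0\}}$ is studied in \cite{GM24,GM26,LN}. It behaves differently: its minimizers are $C^{1,1}$ in every dimension, by a theorem of De Philippis, Hirsch and Nahon \cite{DHN}.

Several ideas used below have precedents. Following the quadratic part of a solution from scale to scale is the method of Andersson, Shahgholian and Weiss \cite{ASW10,ASW12,ASW13} for the equation $\Delta u=-\chi_{\{u>0\}}$. For that equation, Monneau and Weiss \cite{MW} used the second variation to exclude singularities in the critical dimension. The oscillation decay of Lemma \ref{L:osc} refines the BMO estimate of \cite{DKV}; a different refinement appears in \cite{DHN}. The reduction to two eigenvalues in Section \ref{S:flow} is in the spirit of Sz\'ekely and Bakirov \cite{SB}, and relies on a theorem of Kwa\'snicki \cite{K}.

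\subsection{Main results}

\subsubsection{Uniqueness and classification of blow-ups}

For integers $k\ge3$ and $l\ge1$ with $d:=k+l\le n$, set
\begin{equation}\label{ab}
\alpha_{k,l}:=\frac1d\bigg(\sqrt{\frac{l(d-2)}{2k}}+1\bigg),\qquad
\beta_{k,l}:=\frac1d\bigg(\sqrt{\frac{k(d-2)}{2l}}-1\bigg).
\end{equation}
Both numbers are positive. Define
\begin{gather*}
P_{k,l}(x):=\frac{\alpha_{k,l}}2\sum_{i=1}^kx_i^2-\frac{\beta_{k,l}}2\sum_{i=k+1}^dx_i^2,
\qquad P_2(x):=\frac{x_1^2+x_2^2}4,\\
c_{k,l}:=\Bigg(\frac{\Gamma(\frac d2-1)}{\Gamma(\frac k2)\Gamma(\frac l2)}\,
\frac{\alpha_{k,l}^{l/2-1}\,\beta_{k,l}^{k/2-1}}{(\alpha_{k,l}+\beta_{k,l})^{d/2-1}}\Bigg)^{1/2}.
\end{gather*}

\begin{theorem}\label{T1}
Let $u$ be a minimizer and let $x_0\in\Sigma$. Exactly one of the following holds, with convergence in $C^1_{\rm loc}(\R^n)$ as $r\to0$, without passing to subsequences.
\begin{itemize}
\item[$\bf1^\circ$] $u_r$ converges to a nonnegative quadratic form of rank at least $5$.
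\item[$\bf2^\circ$] There are $k\ge3$, $l\ge1$ and a rotation $\mathcal O$ such that
$$\frac{u_r}{\sqrt{|\log r|}}\longrightarrow c_{k,l}\,P_{k,l}\circ\mathcal O.$$
\item[$\bf3^\circ$] There are a rotation $\mathcal O$ and numbers $T_r\to+\infty$, with $T_r\le C\sqrt{|\log r|}$, such that $u_r/T_r\to P_2\circ\mathcal O$.
\end{itemize}
\end{theorem}

We call the limit, taken up to a positive factor, the \emph{tangent form} of $u$ at $x_0$. No flatness, density or nondegeneracy is assumed. In particular, at every singular point and for small $r$,
$$cr^2\le\sup_{B_r(x_0)}u^+\le\sup_{B_r(x_0)}|u|\le Cr^2\sqrt{|\log r|}.$$
In case $\bf2^\circ$ the rescaled free boundaries converge to a single cone, whose opening depends only on $k$ and $l$.

\subsubsection{The singular set}

\begin{theorem}\label{T2}
Let $u$ be a minimizer.
\begin{itemize}
\item[$\bf1^\circ$] Outside $\Sigma$, the free boundary is a $C^2$ hypersurface. It has finite area in each compact subset of $\Om$.
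\item[$\bf2^\circ$] The points whose tangent form has rank $j$ lie in countably many Lipschitz graphs of dimension $n-j$.
\item[$\bf3^\circ$] If $n\ge5$, then $\HH^{n-4}(\Sigma)=0$. If $n\le4$, then $\Sigma$ is empty.
\end{itemize}
\end{theorem}

\subsubsection{Sharpness of the classification}

\begin{theorem}\label{T3}
Let $n\ge5$, and let $P$ be either $P_2$ or $P_{k,n-k}$ with $3\le k\le n-1$. There is a minimizer in $B_1$ with $\Sigma=\{0\}$, with tangent form $P$, and with $\sup_{B_r}|u|$ comparable to $r^2\sqrt{|\log r|}$ as $r\to0$.
\end{theorem}

We prove Theorems \ref{T1} and \ref{T2} for all local minimizers whose Laplacian is locally bounded below by a positive constant. This class is stable under the addition of dummy variables (Lemma \ref{L:red}). Hence, within it, every $P_{k,l}$ with $5\le k+l\le n$ occurs, and $\Sigma$ can have dimension $n-5$. Large multiples $p$ of a nonnegative form of rank at least $5$ also belong to this class. Indeed, for compactly supported $\phi$, Rellich's inequality gives $|\{p+\phi\le0\}|\le\int\phi^2/p^2\le\int|\Delta\phi|^2$.

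Thus $P_{3,1}$ is the only form in Theorem \ref{T1} whose occurrence in this class is not decided. Two further points remain open. We do not prove that $T_r\ge c\sqrt{|\log r|}$ always holds in case $\bf3^\circ$. Nor do we prove that $\dim\Sigma\le n-5$, which would be optimal; by Theorem \ref{T2}, only the points with tangent form $P_2$ or $P_{3,1}$ could violate this bound.

\subsection{Organization of the paper}

Section \ref{S:bmo} contains the basic estimates. In Section \ref{S:hess} we introduce a mean Hessian and treat the points where it stays bounded. At the other points its direction approaches a sphere in the space of matrices, where it approximately follows a gradient flow. The equilibria of this flow are found in Section \ref{S:flow}. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S:conv}, \ref{S:size} and \ref{S:ex}, respectively.

\section{BMO estimates and first variation}\label{S:bmo}

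For symmetric matrices we write $p_A(x):=\frac12Ax\cdot x$, $\langle A,B\rangle:=\tr(AB)$ and $|A|^2:=\langle A,A\rangle$. Eigenvalues are ordered as $\lambda_1\ge\dots\ge\lambda_n$. The symbols $\ls$, $\gs$, $\approx$ denote inequalities up to positive constants. For $v\in C^1$ we set
$$\delta(v):=|\na v|^{-1}\,\HH^{n-1}\llcorner\{v=0,\ \na v\ne0\}.$$
If $x=(x',y)$, then $\delta(v)=\delta(v(\cdot,y))\,dy$ wherever the gradient $\na'v$ in $x'$ is nonzero. If $\na v\ne0$ on the support of a test function $\phi$, then
\begin{equation}\label{var}
\frac d{d\e}\Big|_{0}|\{v+\e\phi\le0\}|=-\int\phi\,d\delta(v),\qquad
\frac{d^2}{d\e^2}\Big|_{0}|\{v+\e\phi\le0\}|=\int\dv(\phi^2X)\,d\delta(v).
\end{equation}
In the second formula $v\in C^2$, and $X$ is any $C^1$ field with $X\cdot\na v=1$.

We often slice in the following way. Let $P$ be a quadratic polynomial with $\lambda_2=\lambda_2(D^2P)>0$, and let $x'\in\R^2$ be the coordinates along the first two eigenvectors. The sublevel sets of $P(\cdot,y)$ are ellipses, so
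\begin{equation}\label{slice}
\big|\{x':|P(x',y)|\le b\}\big|\le\frac{4\pi b}{\lambda_2},\qquad
\delta(P(\cdot,y))(\R^2)\le\frac{2\pi}{\lambda_2}.
\end{equation}

We say that $u\in W^{2,2}_{\rm loc}(\Om)$ is a \emph{local minimizer} if $J[u,B]\le J[u+\phi,B]$ for all balls $B\Subset\Om$ and all $\phi\in W^{2,2}_0(B)$. This property passes to $u_r$. Let $H(x,\rho)$ be the mean of $D^2u$ on $B_\rho(x)$, and let $\omega(x,\rho)^2$ be the mean of $|D^2u-H(x,\rho)|^2$ on that ball.

\begin{lemma}\label{L:osc}
There are $\theta\in(0,\frac12)$ and $C>0$, depending only on $n$, such that for every local minimizer and every $B_\rho(x)\Subset\Om$,
$$\omega(x,\theta\rho)\le\frac12\,\omega(x,\rho)+\frac C{\max\{1,\lambda_2(H(x,\rho))\}}.$$
\end{lemma}

\begin{proof}
Rescale to $B_1$, and write $H$, $\omega$ for the quantities on $B_1$. Take a quadratic polynomial $P$ with $D^2P=H$ and $\|u-P\|_{W^{2,2}(B_1)}\ls\omega$. Let $h\in u+W^{2,2}_0(B_1)$ be biharmonic. Since $h-P$ minimizes $\int|D^2\cdot|^2$ for its boundary data, also $\|h-P\|_{W^{2,2}(B_1)}\ls\omega$. By minimality of $u$,
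$$\int_{B_1}|D^2(u-h)|^2=\int_{B_1}\big(|\Delta u|^2-|\Delta h|^2\big)\le|\{u\le0<h\}|\ls1.$$

Suppose $\lambda_2(H)>0$, and use the coordinates of \eqref{slice}. Put $b(y):=\sup_{x'}(|u-P|+|h-P|)$. Extending both functions to $\R^n$ and using $W^{2,2}(\R^2)\subset L^\infty$, we get $\int b^2\,dy\ls\omega^2$. On $\{u\le0<h\}$ we have $|P|\le b(y)$. By \eqref{slice}, this set has measure $\ls\omega/\lambda_2(H)$.

Interior estimates for $h-P$ give $\omega(0,\theta)\le C\theta\omega+C\theta^{-n/2}\|D^2(u-h)\|_{L^2}$. Choose $C\theta\le\frac14$ and apply Young's inequality.
\end{proof}

Iterating, we recover the local boundedness of $\omega$, as in \cite[Theorem 1.1]{DKV}. The means $H$ on two nested balls of comparable radii differ by at most a constant times the value of $\omega$ on the larger ball. By Poincar\'e's inequality, the means of $\na u$ on $B_\rho(x)$ and $B_{\rho/2}(x)$ differ by $O(\rho\,\omega(x,\rho))$. Summing over dyadic radii around $x$ and $\xi$ gives
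\begin{equation}\label{taylor}
|\na u(\xi)-\na u(x)-H(x,R)(\xi-x)|\ls\int_0^{4R}\big(\omega(x,\rho)+\omega(\xi,\rho)\big)\,d\rho
\qquad\text{if }|\xi-x|\le R.
\end{equation}
In particular $\na u$ is locally log-Lipschitz.

The next two lemmas are close to statements in \cite[Section 4]{DKV} and \cite{M22}.

\begin{lemma}\label{L:mu}
For a local minimizer, $\mu:=-\Delta^2u$ is a nonnegative measure supported in $\{u=0\}$. It equals $\frac12\delta(u)$ in $\{\na u\ne0\}$, and $\mu(B_{\rho/2}(x))\ls\rho^{n-2}\omega(x,\rho)$.
\end{lemma}

\begin{proof}
If $\phi\ge0$ and $\e>0$, passing from $u$ to $u-\e\phi$ does not enlarge the positivity set. Hence $\int\Delta u\,\Delta\phi\le0$. Small variations supported in $\{u\ne0\}$ leave the positivity set unchanged, and for those supported in $\{\na u\neq0\}$ we use \eqref{var}. For the last bound, test the equation $\mu=-\Delta(\Delta u-\tr H(x,\rho))$ with a cut-off function.
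\end{proof}

\begin{lemma}\label{L:red}
If a minimizer has a free boundary point in $\Om$, then $\Delta u$ is locally bounded below by positive constants. Moreover, if $u$ is a local minimizer in $\Om$, then $(x,y)\mapsto u(x)$ is a local minimizer in $\Om\times\R^j$.
\end{lemma}

\begin{proof}
Given $0\le f\in C_0^\infty(\Om)$, solve $-\Delta\phi=f$ with $\phi=0$ on $\p\Om$. Then $\phi\ge0$ and $u-\e\phi$ is admissible, so $\int f\Delta u\ge0$. Thus $\Delta u$ is nonnegative and superharmonic, and the first claim follows unless $\Delta u\equiv0$. In that case $u$ is harmonic and changes sign, so it has a zero with nonzero gradient. Lemma \ref{L:mu} then gives $\mu\ne0$, a contradiction.

For the second claim, let $\phi(x,y)\in W^{2,2}$ have compact support. Then $\int\Delta_xu\,\Delta_y\phi=0$, and $\int|\Delta\phi|^2\ge\int|\Delta_x\phi|^2$ by Fourier transform. It remains to use the minimality of $u$ for almost every $y$.
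\end{proof}

\emph{Until the end of Section \ref{S:size}, we assume that $n\ge5$ and that $u$ is a local minimizer with $\Delta u$ locally bounded below by positive constants.} This suffices by Lemma \ref{L:red}. Indeed, if $n\le4$, Theorem \ref{T2} in dimension five gives $\HH^1(\Sigma\times\R^{5-n})=0$, so $\Sigma$ is empty. Since $u$ has no local maximum, its free boundary in $\Om$ is $\{u=0\}$.

\section{The mean Hessian, and the points of quadratic growth}\label{S:hess}

Fix $x_0\in\Sigma$, say $x_0=0$. Write $r=e^{-t}$ and $\mu_r:=-\Delta^2u_r$. Constants may depend on $u$ and $x_0$, but not on $t$, which is taken large. With $c_n:=1/(2(n-2)|\mathbb S^{n-1}|)$, the function $\Phi(x):=-c_n|x|^{4-n}/(n-4)$ satisfies
$$-\Delta^2\Phi=\delta_0,\qquad D^2\Phi(x)=c_n|x|^{2-n}\Big(I-(n-2)\frac{x\otimes x}{|x|^2}\Big).$$
Let $\zeta$ be a smooth radial function, equal to $0$ in $B_{1/2}$ and to $1$ outside $B_1$, such that $\psi:=x\cdot\na\zeta>0$ for $\frac12<|x|<1$. Define
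$$A(t):=\int u_r\,\Upsilon\,dx,\quad\text{where }\Upsilon:=-\Delta^2(\zeta D^2\Phi),\qquad T(t):=\tr A(t).$$
The kernel $\Upsilon$ is smooth and supported in $\overline{B_1}$, and $D^2\delta_0-\Upsilon=-\Delta^2((1-\zeta)D^2\Phi)$. Hence $\int h\Upsilon=D^2h(0)$ for every biharmonic $h$, in particular for quadratic polynomials. Poincar\'e's inequality and \eqref{taylor} now give
\begin{equation}\label{rough}
|A(t)-H(0,r)|\ls\omega(0,r),\qquad\|u_r-p_{A(t)}\|_{C^1(B_R)}\le C_R.
\end{equation}

Since $A(t)=-\int u\,\Delta^2\big(\zeta(e^tx)D^2\Phi\big)$, differentiation yields the exact formula
\begin{equation}\label{ode}
A'=\int\psi\,D^2\Phi\,d\mu_r=m\,\big(I-(n-2)M\big),\qquad T'=2m.
\end{equation}
Here $m(t)\ls1$ is the mass of the measure $c_n\psi|x|^{2-n}\mu_r$, and $M(t)$ is the average of $x\otimes x/|x|^2$ with respect to it (terms containing $M$ are zero when $m=0$). So $M\ge0$ and $\tr M=1$. In particular $T$ is nondecreasing and $|A'|\ls T'$.

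The quadratic form
$$Q(A):=|A|^2-\tfrac12(\tr A)^2$$
is almost conserved. Indeed, by \eqref{ode}, and since $u_r=0$ on $\supp\mu_r$,
\begin{equation}\label{Q}
\frac d{dt}Q(A)=-2(n-2)\,m\,\langle A,M\rangle=4(n-2)c_n\int\psi\,|x|^{-n}(u_r-p_A)\,d\mu_r.
\end{equation}

\begin{prop}\label{P:fin}
If $T$ is bounded, then case $\bf1^\circ$ of Theorem \ref{T1} holds.
\end{prop}

\begin{proof}
By \eqref{ode}, $A(t)$ has a limit $A_\infty$, and $|x|^{2-n}$ is $\mu$-integrable in a punctured neighborhood of $0$. As $\mu(\{0\})=0$, we get $\mu_r\to0$ locally. By \eqref{taylor}, the family $u_r$ is precompact in $C^1_{\rm loc}$. Any limit $v$ is biharmonic and is $O(|x|^2\log|x|)$ at infinity, so it is a polynomial of degree at most two. Since $v(0)=0$, $\na v(0)=0$ and $\int v\Upsilon=A_\infty$, we have $v=p:=p_{A_\infty}$.

The lower bound on $\Delta u$ gives $\tr A_\infty>0$. If $p$ changed sign, then $\mu_r\to\frac12\delta(p)\ne0$ near a regular zero of $p$. Therefore $p\ge0$, and $p>0$ almost everywhere.

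For a test function $\phi\ge0$, comparison with $u_r-\phi$ gives $|\{0<u_r\le\phi\}|\le\int|\Delta\phi|^2+2\int\phi\,d\mu_r$. In the limit,
$$|\{p<\phi\}|\le\int|\Delta\phi|^2.$$
Suppose that $p$ has rank at most $4$. Then $p\le C|x'|^2$ in suitable coordinates $(x',y)\in\R^4\times\R^{n-4}$. Take $\phi=2C\rho^2\eta_\rho(x')\eta(y)$, where $\eta$ is a fixed cut-off and $\eta_\rho$ is a logarithmic cut-off, with $\eta_\rho=1$ for $|x'|\le\rho$ and $\|\eta_\rho\|^2_{W^{2,2}(\R^4)}\ls1/|\log\rho|$. We obtain $\rho^4\ls\rho^4/|\log\rho|$, which is false for small $\rho$.
\end{proof}

When $T$ is unbounded, the error in \eqref{rough} is much smaller.

\begin{lemma}\label{L:fine}
Suppose $T\to\infty$, and fix $R_0\ge1$. Let $t$ be large, and let $H$, $\omega$ refer to $u_r$. For $x\in B_{R_0}$ and $e^{-T^{3/2}}\le R\le R_0$:
\begin{itemize}
\item[(a)] $\omega(x,R)\ls1/T$, \ $|H(x,R)-A|\ls T^{-1}\log(2R_0/R)$, \ and \ $\mu_r(B_R(x))\ls R^{n-2}/T$;
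\item[(b)] $|\na u_r(\xi)-\na u_r(x)-H(x,R)(\xi-x)|\ls R/T$ for $|\xi-x|\le R$;
\item[(c)] if $|\na u_r(x)|\gs TR$, then $u_r$ is $C^2$ near $x$ and $|D^2u_r(x)-H(x,R)|\ls1/T$.
\end{itemize}
Moreover,
\begin{equation}\label{fine}
\|u_r-p_A\|_{C^1(B_{R_0})}\ls\frac1T,\qquad m\ls\frac1T,\qquad T\ls\sqrt t,\qquad|Q(A)|\ls\log T.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{rough} and \eqref{Q}, $|Q(A)|\ls T$. Hence $\lambda_1\le|A|\le\frac34T$, and $T\le\lambda_1+(n-1)\lambda_2$ gives $\lambda_2(A)\gs T$.

Since $T\ls t$, we have $re^{\sqrt T}\to0$. For $1\le\rho\le e^{\sqrt T}$ we therefore have $\omega(x,\rho)\ls1$ and $|H(x,\rho)-A|\ls\sqrt T$, so that $\lambda_2(H(x,\rho))\gs T$. Iterating Lemma \ref{L:osc} from the radius $e^{\sqrt T}$, we get $\omega(x,\rho)\ls1/T$ for $1\le\rho\le e^{\sqrt T/2}$. In particular $|H(x,R_0)-A|\ls1/T$. The iteration continues to smaller radii as long as $\lambda_2(H)\ge\frac12\lambda_2(A)$, and each step changes $H$ by $O(1/T)$. So it reaches the radius $e^{-2T^{3/2}}$. With Lemma \ref{L:mu}, this proves (a). Claim (b) follows from \eqref{taylor}, using $\omega\ls1$ below that radius.

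Under the assumption of (c), part (b) shows that $|\na u_r-\na u_r(x)|\le\frac12|\na u_r(x)|$ in a ball $B=B_{cR}(x)$. The zero set in $B$ lies in a Lipschitz graph, so $\mu_r(B\cap B_\rho(\xi))\ls\rho^{n-1}/(TR)$ for all $\xi$ and $\rho$. Thus $\Phi*(\mu_r\llcorner B)$ has a continuous Hessian of size $O(1/T)$. It differs from $u_r$ by a function biharmonic in $B$, and (c) follows from interior estimates and (a).

Finally, (a) and (b) give the first two bounds in \eqref{fine}. Then $TT'\ls1$, and $|\frac d{dt}Q(A)|\ls T'/T$ by \eqref{Q}.
\end{proof}

\section{A gradient flow on quadratic forms, and its equilibria}\label{S:flow}

If $T\to\infty$, then by \eqref{fine} the matrix $A/T$ approaches the sphere
$$\mathcal S:=\{N:\ \tr N=1,\ |N|^2=\tfrac12\}.$$
A matrix of $\mathcal S$ with a negative eigenvalue has at least three positive ones. Otherwise we would have $1<\lambda_1+\lambda_2^+\le\sqrt2\,|N|=1$.

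Let $\mathcal G$ be the standard Gaussian density on $\R^n$, and let $V(N):=\int_{\{p_N>0\}}\mathcal G$. This function is continuous on nonzero matrices. On the open set $\mathcal U:=\{\lambda_3>0>\lambda_n\}$, define
$$D(N):=\int\mathcal G\,d\delta(p_N)>0,\qquad F(N):=\frac12\int\psi\,D^2\Phi\,d\delta(p_N),\qquad Y(N):=\frac{F(N)}{\tr F(N)}-N.$$
Let $\Psi(s):=\prod_j(1-is\lambda_j(N))^{-1/2}$ be the characteristic function of $p_N$ under $\mathcal G$. For $N\in\mathcal U$ it is $O(|s|^{-2})$ at infinity.

\begin{lemma}\label{L:V}
On $\mathcal U$, the function $V$ is $C^1$, the maps $D$, $F$, $Y$ are continuous, $\tr F=D/2$, and
\begin{equation}\label{Ffour}
F(N)=\frac1{8\pi}\int_\R\Psi(s)\,(-isN)(I-isN)^{-1}\,ds.
\end{equation}
In particular $Y(N)$ commutes with $N$. If $\tr N=1$, then
\begin{equation}\label{lyap}
\langle\na V(N),Y(N)\rangle=D(N)\big(Q(N)-|Y(N)|^2\big).
\end{equation}
\end{lemma}

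\begin{proof}
By \eqref{slice}, $\delta(p_N-c)(B_\rho(x))\ls\rho^{n-2}$, uniformly in $c$ and $x$. So the $\eta$-neighborhood of $\ker N$ contributes $O(\eta)$ to $\int\mathcal G\,d\delta(p_N-c)$, and this integral is continuous at $c=0$. By the coarea formula, it is the density of $p_N$ under $\mathcal G$. The same applies with the weight $x\otimes x$. Fourier inversion gives
$$D=\frac1{2\pi}\int_\R\Psi\,ds,\qquad
\int x\otimes x\;\mathcal G\,d\delta(p_N)=\frac1{2\pi}\int_\R\Psi\,(I-isN)^{-1}ds=2\na V.$$
The last equality comes from differentiating $V=\frac12+\frac1{2\pi}\int_\R\operatorname{Im}\Psi(s)\,ds/s$ under the integral sign.

In polar coordinates $x=\rho\sigma$ we have $\delta(p_N)=\rho^{n-3}d\rho\,d\nu(\sigma)$ for a measure $\nu$ on the sphere. Since $\int\psi\,d\rho/\rho=1$, $\int\mathcal G\rho^{n-3}d\rho=2c_n$ and $\int\mathcal G\rho^{n-1}d\rho=2(n-2)c_n$,
$$F=\frac{c_n}2\int\big(I-(n-2)\sigma\otimes\sigma\big)d\nu=\frac14\int(I-x\otimes x)\,\mathcal G\,d\delta(p_N)=\frac14(D\,I-2\na V).$$
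This gives $\tr F=c_n\nu(\mathbb S^{n-1})=D/2$, formula \eqref{Ffour}, and $\na V=D\,(\frac12I-N-Y)$. As $V$ is homogeneous of degree zero, $\langle\na V,N\rangle=0$. If $\tr N=1$, it follows that $\langle N,Y\rangle=-Q(N)$ and $\tr Y=0$. This proves \eqref{lyap}.
\end{proof}

We use the following consequence of \cite[Corollary 1.2]{K}. \emph{Let $g$ be the density of an infinitely divisible law with L\'evy measure $\nu(x)dx$, where $x\nu(x)$ and $x\nu(-x)$ are completely monotone on $(0,\infty)$. Then the convolution of $g$ with any centered Gaussian has a second derivative which changes sign exactly twice.} This applies to real linear combinations of independent gamma variables, because $x\nu(\pm x)$ is then a positive combination of decaying exponentials. Their densities are real analytic away from $0$, as one sees by rotating the two half-lines of integration in the inversion formula. Letting the variance of the Gaussian tend to zero, we get for such densities that
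\begin{equation}\label{bell}
g''\text{ changes sign at most twice on }\R\setminus\{0\}.
\end{equation}

\begin{prop}\label{P:eq}
If $N\in\mathcal S\cap\mathcal U$ and $Y(N)=0$, then $p_N$ is a rotation of some $P_{k,l}$, and $D(N)=c_{k,l}^2$.
\end{prop}

\begin{proof}
Since $F(N)$ is a multiple of $N$, formula \eqref{Ffour} shows that $\int s\Psi(s)(1-isb)^{-1}ds$ has the same value for all nonzero eigenvalues $b$. Suppose that there are three distinct ones, $b_1$, $b_2$, $b_3$. Put $\widetilde\Psi:=\Psi\prod_{j=1}^3(1-isb_j)^{-1}$. Subtracting the three integrals in pairs gives $\int s^2(1-isb_j)\widetilde\Psi\,ds=0$ for each $j$. Hence
$$\int s^2\,\widetilde\Psi\,ds=\int s^3\,\widetilde\Psi\,ds=0.$$
Let $g_3$ be the density with characteristic function $\widetilde\Psi$. Set $g_2:=g_3+b_3g_3'$ and $g_1:=g_2+b_2g_2'$; each of these operations removes one factor from $\widetilde\Psi$. All three functions are densities of combinations of independent gamma variables, with coefficients of both signs. None is therefore affine on a half-line. Also $g_3\in C^3$ and $g_2\in C^2$, the corresponding derivatives vanish at infinity, and $g_3''(0)=g_3'''(0)=0$. In particular $g_2''(0)=0$.

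We apply Rolle's argument twice. Let $f$ be bounded and continuous, and be analytic and not identically zero on each of $(-\infty,0)$ and $(0,\infty)$. Choose $j$ zeros of $f$, and let $b\ne0$. The function $e^{x/b}f$ vanishes at these zeros and at one of $\pm\infty$. These $j+1$ points bound $j$ disjoint open intervals, and $f+bf'$ takes both signs in each of them, at points other than $0$.

The function $g_3''$ has at least two zeros, since $g_3'$ has a positive maximum and a negative minimum. Choose $0$ and one other zero. Then $g_2''=g_3''+b_3g_3'''$ vanishes in each of two disjoint intervals that do not contain $0$. So $g_2''$ has three zeros. Consequently $g_1''$ takes both signs in each of three disjoint intervals, which contradicts \eqref{bell}.

Thus the nonzero eigenvalues are $\alpha>0$, with multiplicity $k\ge3$, and $-\beta<0$, with multiplicity $l\ge1$. The equations $k\alpha-l\beta=1$ and $k\alpha^2+l\beta^2=\frac12$ give $(\alpha+\beta)^2=(d-2)/(2kl)$, and then \eqref{ab}. Finally, $D(N)$ is the density at $0$ of a difference of two gamma variables:
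\[D(N)=\int_0^\infty\frac{x^{k/2-1}e^{-x/\alpha}}{\Gamma(k/2)\alpha^{k/2}}\cdot\frac{x^{l/2-1}e^{-x/\beta}}{\Gamma(l/2)\beta^{l/2}}\,dx=c_{k,l}^2.\qedhere\]
\end{proof}

\section{Convergence of the blow-ups, and proof of Theorem \ref{T1}}\label{S:conv}

In this section $T\to\infty$. We set $N:=A/T$ and $\tau:=\log T$. By \eqref{fine},
\begin{equation}\label{hat}
\hat u:=u_r/T=p_N+O(T^{-2})\ \text{ in }C^1_{\rm loc},\qquad|Q(N)|\ls T^{-2}\log T.
\end{equation}
So it suffices to prove that $N$ converges and to identify the limit.

\subsection{Tangent forms that change sign}

\begin{prop}\label{P:ind}
If $\liminf_{t\to\infty}V(N(t))<1$, then case $\bf2^\circ$ of Theorem \ref{T1} holds.
\end{prop}

\begin{proof}
We first show that, while $N$ lies in a fixed compact subset of $\mathcal U$,
\begin{equation}\label{approx}
TA'=F(N)+O(T^{-1/2}).
\end{equation}
Let $\eta:=T^{-1/2}$ and let $g$ be an entry of $\psi D^2\Phi$. The set $B_1\cap\{|Nx|\le2\eta\}$ is covered by $O(\eta^{3-n})$ balls of radius $\eta$. Its measure is $O(\eta)$ both for $T\mu_r$, by Lemma \ref{L:fine}(a), and for $\delta(p_N)$, by \eqref{slice}. Take a cut-off $\chi$ equal to $0$ on $\{|Nx|\le\eta\}$ and to $1$ on $\{|Nx|\ge2\eta\}$, and put $X:=Nx/|Nx|^2$. On $\supp(g\chi)$ we have $T\mu_r=\frac12\delta(\hat u)$ and $X\cdot\na\hat u=1+O(T^{-2}/\eta)$. By the divergence theorem,
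$$\int g\chi\,d\delta(\hat u)=-\int_{\{\hat u>0\}}\dv(g\chi X)+O(T^{-2}/\eta).$$
The same holds for $p_N$, with no error. The integrand on the right is $O(\eta^{-2})$. By \eqref{slice} and \eqref{hat}, the sets $\{\hat u>0\}$ and $\{p_N>0\}$ differ in $B_1$ by measure $O(T^{-2})$. This proves \eqref{approx}.

In the same range $T'>0$, so $\tau$ can serve as time. By \eqref{approx}, \eqref{lyap} and \eqref{hat},
\begin{equation}\label{flow}
\frac{dN}{d\tau}=Y(N)+O(e^{-\tau/2}),\qquad\frac d{d\tau}V(N)=-D(N)|Y(N)|^2+O(e^{-\tau/2}).
\end{equation}
There are $\e>0$ and arbitrarily large times with $V(N)\le1-2\e$. The set $\mathcal S\cap\{V\le1-\e\}$ is a compact subset of $\mathcal U$, and $N$ approaches $\mathcal S$. So \eqref{flow} holds at all large times with $V(N)\le1-\e$. Its error is integrable, and hence $V(N)\le1-\e$ from some time on.

It follows that $\int^\infty|Y(N)|^2d\tau<\infty$. Since $N$ is Lipschitz in $\tau$, we get $Y(N)\to0$. The limit set of $N$ is connected, and by Proposition \ref{P:eq} it lies in finitely many orbits of the rotation group. So it lies in a single orbit, that of some $D^2P_{k,l}$.

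It remains to exclude a slow rotation. Near this orbit the eigenvalues form separate clusters around $\alpha_{k,l}$, $-\beta_{k,l}$ and possibly $0$. The spectral projection $\Pi(N)$ of each cluster is a smooth function of $N$. Its derivative vanishes in every direction that commutes with $N$, and $Y(N)$ is such a direction. So \eqref{flow} gives $\frac d{d\tau}\Pi(N)=O(e^{-\tau/2})$. The projections therefore converge, and so does $N$.

Finally, the trace of \eqref{approx} gives $(T^2)'\to c_{k,l}^2$. Hence $T/\sqrt t\to c_{k,l}$.
\end{proof}

\subsection{The semidefinite tangent form}

\begin{prop}\label{P:deg}
If $V(N(t))\to1$, then case $\bf3^\circ$ of Theorem \ref{T1} holds, and for large $t$
\begin{equation}\label{small}
|\lambda_j(A)|\ls\frac{\log T}T\qquad\text{for all }j\ge3.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the eigenvalues of $N$ converge.} Every limit point of $N$ lies in $\mathcal S$ and is nonnegative, because $V=1$ there. Since $|A'|\ls T'$, the matrix $N$ is a Lipschitz function of $\tau$. By \eqref{ode} and \eqref{hat}, for almost every $\tau$,
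$$\frac{dN}{d\tau}=\frac{I-(n-2)M}2-N,\qquad\langle N,M\rangle=O(T^{-2}).$$
Let $\tau_j\to\infty$. Along a subsequence, $N(\tau_j+\cdot)\to\bar N$ uniformly on $[0,1]$, and $M(\tau_j+\cdot)\rightharpoonup\bar M$ weakly. The limits satisfy the same equation, with $\bar N\ge0$, $\bar M\ge0$, $\tr\bar M=1$ and $\langle\bar N,\bar M\rangle=0$. So the range of $\bar M$ lies in $\ker\bar N$ almost everywhere.

At an interior point of differentiability, $v\cdot\bar N'v=0$ for all $v\in\ker\bar N$, because $\bar N\ge0$. Taking the trace of the equation over $\ker\bar N$, we find $\dim\ker\bar N=n-2$ almost everywhere. A matrix of rank two in $\mathcal S$ has eigenvalues $\frac12,\frac12,0,\dots,0$. By continuity these are the eigenvalues of $\bar N(0)$, and so they are the limits of the eigenvalues of $N$.

\emph{Step 2: proof of \eqref{small}.} Let $\Pi$ be the spectral projection of $A$ for $\lambda_3,\dots,\lambda_n$. Put $B:=A\Pi$ and $b:=|B|$, so that $b=o(T)$. At a given time, write $x=(x',y)$ with $y=\Pi x$. The identity
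$$Q(A)=\tfrac12(\lambda_1-\lambda_2)^2+b^2-\big(T-\tfrac12\tr B\big)\tr B$$
and \eqref{fine} give $\tr B\ge-CT^{-1}\log T$. By \eqref{ode},
\begin{equation}\label{bprime}
\tfrac12(b^2)'=\langle B,A'\rangle=m\tr B-2(n-2)c_n\int\psi|x|^{-n}p_B\,d\mu_r.
\end{equation}
On $B_1\cap\supp\mu_r$ we have
\begin{equation}\label{onsupp}
-p_B(y)=p_{A-B}(x')+O(1/T),\qquad\text{where }p_{A-B}(x')\approx T|x'|^2.
\end{equation}

We claim that $b'\gs T'$ whenever $b>LT^{-1}\log T$, if $L$ is a large constant. If $\tr B\ge b/2$, this follows at once from \eqref{bprime} and \eqref{onsupp}. If $\tr B<b/2$, then $\lambda_n\le-cb$. So $p_B(y)\le-cb$ on a subset of $\{0.6\le|y|\le0.9\}$ of measure $\gs1$. For such $y$, by \eqref{fine}, the function $u_r(\cdot,y)$ vanishes on a closed curve around $x'=0$, on which $|x'|\approx\sqrt{b/T}$ and $|\na'u_r|\approx\sqrt{bT}$. This curve has mass $\gs1/T$ for $\delta(u_r(\cdot,y))$. Since $m\ls1/T$, we obtain
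$$-\int\psi|x|^{-n}p_B\,d\mu_r\ge\frac{cb}T-\frac{Cm}T\ge m\Big(c'b-\frac CT\Big).$$
The claim again follows from \eqref{bprime}.

The function $T^{-1}\log T$ is nonincreasing. So if $b>LT^{-1}\log T$ at one large time, this persists, and then $b\ge cT-C$. This contradicts $b=o(T)$ and proves \eqref{small}.

\emph{Step 3: the projection converges.} By \eqref{small} and \eqref{onsupp}, $|x'|\ls T^{-1}\sqrt{\log T}$ on $B_1\cap\supp\mu_r$. The same bound holds for $(I-\Pi)M\Pi$. The spectral gap is comparable to $T$, so
$$|\Pi'|\ls\frac{|(I-\Pi)A'\Pi|}T\ls\frac{\sqrt{\log T}}{T^2}\,T'.$$
This is integrable. Hence $\Pi$ and $N$ converge. The bound on $T$ is in \eqref{fine}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Since $T$ is nondecreasing, Propositions \ref{P:fin}, \ref{P:ind} and \ref{P:deg} cover all cases.
\end{proof}

\section{Size of the singular set, and proof of Theorem \ref{T2}}\label{S:size}

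Near a regular free boundary point, $\mu(B_\rho(x))\ls\rho^{n-1}$. So $u$ is $C^2$ there, as in Lemma \ref{L:fine}(c). The area measure of the regular part is $2|\na u|\mu$, which is locally finite in $\Om$. This proves $\bf1^\circ$.

By the $C^1$ convergence in Theorem \ref{T1}, every limiting direction of $\Sigma$ at $x_0$ lies in the kernel of the tangent form. Claim $\bf2^\circ$ follows from the standard cone criterion; see \cite[Lemma 15.13]{Mat}.

Let $\Sigma_{3,1}$ and $\Sigma_2$ be the sets of points whose tangent form is a rotation of $P_{3,1}$ and of $P_2$, respectively. All other tangent forms have rank at least $5$. So $\bf3^\circ$ reduces to Propositions \ref{P:31} and \ref{P:2} below.

In both proofs we use Lemma \ref{L:fine} with a large fixed $R_0$. By the \emph{cut-offs of a set} $E$ we mean smooth functions $0\le\chi_i\le1$, equal to $1$ where $\dist(\cdot,E)\le2^{-i}$ and to $0$ where $\dist(\cdot,E)\ge2^{1-i}$, with $|\na^j\chi_i|\ls2^{ij}$ for $j=1,2$.

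\subsection{The tangent form $P_{3,1}$}

\begin{prop}\label{P:31}
$\HH^{n-4}(\Sigma_{3,1})=0$.
\end{prop}

\begin{proof}
Suppose not. By $\bf2^\circ$, there are a Lipschitz graph of dimension $n-4$ and a point $x_0\in\Sigma_{3,1}$ on it, at which the graph has a tangent plane and $\Sigma$ has density one in the graph. This plane must be the kernel of the tangent form. Use coordinates $(x',y)\in\R^4\times\R^{n-4}$ in which the tangent form is $P=P_{3,1}(x')$. Let $\mathcal Y$ be the projection to the $y$ variables of the singular set of $u_r$ in $\overline{B_1}$. Then $|\mathcal Y|\gs1$ for small $r$. We contradict this by a second variation.

\emph{Step 1: the test function.} Put $\rho_*:=e^{-T^{3/2}}$. By Lemma \ref{L:fine}, as $r\to0$,
\begin{equation}\label{lin}
\na\hat u(\xi)-\na\hat u(x)=D^2P\,(\xi-x)+o(1)|\xi-x|
\end{equation}
uniformly for bounded $x$, $\xi$ with $|\xi-x|\ge\rho_*$. Let $Z:=\{|x'|\le1,\ |y|\le2,\ \na'\hat u=0\}$. By a degree argument, for each $|y|\le2$ there is a point $(\gamma(y),y)\in Z$. For $y\in\mathcal Y$ we choose it to be singular. Put $f(y):=\hat u(\gamma(y),y)$.

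By \eqref{lin}, any two points $(x',y)$, $(\bar x',\bar y)$ of $Z$ satisfy $|x'-\bar x'|\le|y-\bar y|+\rho_*$. So the function $\ell:=\dist(\cdot,Z)$ satisfies
$$\ell(x',y)\le|x'-\gamma(y)|\le2\ell(x',y)+\rho_*,\qquad|\{\ell\le\rho\}|\ls\rho^4\quad\text{for }\rho_*\le\rho\le1.$$
Let $S:=\lceil T^{5/4}\rceil$, so that $2^{-3S}\gg\rho_*$. Let $\chi_i$ be the cut-offs of $Z$, and let $\eta(y)$ be a cut-off supported in $\{|y|<2\}$ and equal to $1$ on $\{|y|\le1\}$. Define
$$\phi:=\frac{\eta(y)}S\bigg(\sum_{i=1}^S\chi_i-\sum_{i=2S+1}^{3S}\chi_i\bigg).$$
Then $\phi$ is supported in $\{2^{-3S}\le\ell\le1\}$, it equals $\eta$ on $\{2^{-2S}\le\ell\le2^{-S}\}$, and $|\na^j\phi|\ls S^{-1}\ell^{-j}$ for $j=1,2$. Hence $\int|\Delta\phi|^2\ls1/S$.

By \eqref{lin} and Lemma \ref{L:fine}(c), wherever $2^{-3S-4}\le|x'-\gamma(y)|\le8$ we have $\na'\hat u\ne0$, $\hat u\in C^2$ and $D^2\hat u=D^2P+o(1)$. For functions on $\R^4$, set
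$$\mathcal L_v(g):=\int\dv\Big(g\frac{\na v}{|\na v|^2}\Big)d\delta(v)=\frac d{dc}\Big|_0\int g\,d\delta(v-c).$$
Minimality and \eqref{var}, with $X=\na'u_r/|\na'u_r|^2$, give
\begin{equation}\label{stab}
\frac1{T^2}\int I(y)\,dy\le2\int|\Delta\phi|^2\ls\frac1S,\qquad\text{where }I(y):=\mathcal L_{\hat u(\cdot,y)}\big(\phi^2(\cdot,y)\big).
\end{equation}

\emph{Step 2: the model.} Take a smooth $\vartheta\ge0$, supported in $(\frac12,2)$, with $\sum_{i\in\mathbb Z}\vartheta(2^i\rho)=1$. We regard it also as a radial function on $\R^4$. Write $\alpha$, $\beta$ for the coefficients of $P_{3,1}$, and let $R:=((\beta x_4^2+2c)/\alpha)^{1/2}$ and $\rho:=(R^2+x_4^2)^{1/2}$. For small $c$,
$$\int\vartheta\,d\delta(P-c)=\frac{4\pi}\alpha\int R\,\vartheta(\rho)\,dx_4,
\qquad\text{so}\qquad
\mathcal L_P(\vartheta)=\frac{4\pi}{\alpha^2}\int\Big(\frac{\vartheta(\rho)}R+\frac R\rho\,\vartheta'(\rho)\Big)dx_4.$$
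At $c=0$ both $R$ and $\rho$ are multiples of $|x_4|$, so the second term integrates to zero. Thus $\mathcal L_P(\vartheta)>0$.

\emph{Step 3: summing over scales.} Fix $y$ and split $\phi^2$ by the partition $\vartheta(2^i|x'-\gamma(y)|)$. This gives $O(S)$ terms. In $\R^4$ the quantity $\mathcal L$ is invariant under quadratic rescaling. On the $i$-th annulus, rescaled to unit size, $\hat u$ becomes $4^if(y)+P+o(1)$ in $C^2$, and $\phi^2$ becomes a constant $\phi_i^2\in[0,1]$ plus $O(1/S)$ in $C^1$.

If $4^i|f(y)|$ is below a small constant, the $i$-th term is therefore at least $c\phi_i^2-C/S$. If $4^i|f(y)|$ is above a large constant, the annulus contains no zero and the term vanishes. There are $O(1)$ other terms, each of size $O(1)$. Hence $I(y)\ge-C$ for all $y$. For $y\in\mathcal Y$ we have $f(y)=0$, and so $I(y)\ge cS-C$. Now \eqref{stab} gives $S^2\ls T^2$, which is false for large $T$.
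\end{proof}

\subsection{The tangent form $P_2$}

Here the set $\{u\le0\}$ is thin, and we use second differences in place of the second variation. The next lemma treats one planar slice.

\begin{lemma}\label{L:slice}
Let $T$ be large. Let $v$ be smooth in a disc containing $B_1\subset\R^2$, with $D^2v=\diag(\lambda_1,\lambda_2)+O(1)$ and $\lambda_1\approx\lambda_2\approx T$. Suppose that $v$ attains its minimum $f\in[-1,1]$ at $0$. Let $\phi$ be smooth, with $0\le\phi\le s\le1$, $|\na\phi|\le G_1$ and $|D^2\phi|\le G_2$. Put $\phi_0:=\phi(0)$ and $a(\e):=|\{v+\e\phi\le0\}|$. Then
$$a(1)+a(-1)-2a(0)\ge\frac cT(\phi_0-|f|)^+-\frac C{T^2}\,\frac{\phi_0^2}{\phi_0+|f|}-\frac CT\big(G_1^2+sG_2\big),$$
where $0/0$ is read as $0$.
\end{lemma}

\begin{proof}
After a linear change of variables that preserves area, $D^2v=\lambda I+O(1)$ with $\lambda\approx T$. Let $L$ be a large constant.

Suppose first that $|f|\le L(\phi_0+G_1^2/T)$. For $|\e|\le1$, the sets in question lie in a disc of radius $R\ls\sqrt{\phi_0/T}+G_1/T$. In that disc, $v+\e\phi=f+\e\phi_0+\frac\lambda2|x|^2+O(R^2+G_1R)$. Hence
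$$a(\e)=\frac{2\pi}\lambda(f+\e\phi_0)^-+O\Big(\frac{\phi_0}{T^2}+\frac{G_1^2}T\Big).$$
The second difference of $(f+\e\phi_0)^-$ is $(\phi_0-|f|)^+$. Either $\phi_0\le G_1^2/T$ or $|f|\le2L\phi_0$, and in both cases the error has the required form.

Suppose next that $|f|>L(\phi_0+G_1^2/T)$. Then $(\phi_0-|f|)^+=0$ and $\phi(x)\le L^{-1/2}(|f|+T|x|^2)$. If $f>0$, all the sets are empty. If $f<0$, put $R:=\sqrt{|f|/T}$, so that $G_1\le L^{-1/2}TR$. For $|\e|\le1$, the zero set of $v_\e:=v+\e\phi$ is a radial graph on which $|x|\approx R$ and $\p_{|x|}v_\e\approx|\na v_\e|\approx TR$. So $\delta(v_\e)$ has mass $\ls1/T$.

Let $X:=\na v_\e/|\na v_\e|^2$ and $\nu:=\na v_\e/|\na v_\e|$. Then $\dv X=(\Delta v_\e-2\p_{\nu\nu}v_\e)/|\na v_\e|^2$. The term $\lambda I$ cancels in the numerator, because we are in the plane. By \eqref{var}, with the supremum taken over the zero set,
$$|a''(\e)|\ls\frac1T\sup\Big(\frac{\phi^2(1+G_2)}{T|f|}+\frac{\phi\,G_1}{\sqrt{T|f|}}\Big)\ls\frac{\sup\phi^2\,(1+G_2)}{T^2|f|}+\frac{G_1^2}T.$$
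On that set, $\phi^2\ls\phi_0^2+G_1^2|f|/T$ and $\phi^2\ls s|f|$. The claim follows.
\end{proof}

\begin{prop}\label{P:2}
$\HH^{n-4}(\Sigma_2)=0$.
\end{prop}

\begin{proof}
The set $\Sigma_2$ is a countable union of sets $E_0$, on each of which \eqref{small} holds with a common constant and from a common time on. We show that $\HH^{n-4}_\infty(E_0\cap B_r(x_0))=o(r^{n-4})$ at every $x_0\in E_0$. By the density theorem \cite[2.10.19(2)]{Fed}, this implies $\HH^{n-4}(E_0)=0$.

Rescale at $x_0$ and let $E:=B_1\cap r^{-1}(E_0-x_0)$. Use coordinates $(x',y)\in\R^2\times\R^{n-2}$ that diagonalize $A$. Put
$$K:=\log T,\qquad S:=\lceil K^3\rceil,\qquad\kappa_i:=2^{-i(n-4)}n_i,$$
where $n_i$ is the largest cardinality of a $2^{-i}$-separated subset of $E$. It suffices to prove that $\kappa_S\to0$ as $r\to0$.

\emph{Step 1: smoothing.} Mollify $u_r$ at scale $\rho_0:=e^{-S^2}$ and add a constant. By Lemma \ref{L:fine}, this gives a smooth $v$ such that, on the cylinder $\{|x'|\le3,\ |y|\le2\}$,
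$$0\le v-u_r\ls T\rho_0,\qquad D^2v=A+O(1),\qquad v=p_A+O(1/T)\text{ in }C^1.$$
Each slice $v(\cdot,y)$ is convex. It attains its minimum $f(y)=O(K/T)$ at a point $\gamma(y)=o(1)$. We claim that, for $z=(z',z'')\in E$ and $2^{-S-2}\le\rho\le\frac18$,
\begin{equation}\label{near}
|\gamma(y)-z'|\le\rho\quad\text{and}\quad|f(y)|\ls K\rho^2/T\qquad\text{whenever }|y-z''|\le\rho.
\end{equation}
Indeed, the mean Hessian at $z$ at scale $2\rho$ is $H(z,2\rho)+O(1/T)=A+O(S/T)$. By \eqref{small} at $z$, it is within $O(K/T)$ of a matrix $A_z\ge0$ of rank two. The nonzero eigenvalues of $A_z$ are comparable to $T$, and its kernel makes an angle $o(1)$ with the $y$ plane. By Lemma \ref{L:fine}(b), $v=p_{A_z}(\cdot-z)+O(K\rho^2/T)$ in $B_{2\rho}(z)$. In the slice over $y$, the function $p_{A_z}(\cdot-z)$ vanishes at a point of the disc $\{|x'-z'|<\rho\}$ and is $\gs T\rho^2$ on its boundary. This proves \eqref{near}.

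Lemma \ref{L:fine} also gives $|A(z-\bar z)|\ls ST^{-1}|z-\bar z|$ for $z,\bar z\in E$ with $|z-\bar z|\ge2^{-S}$. For such points, therefore,
\begin{equation}\label{sep}
|z''-\bar z''|\ge\tfrac34|z-\bar z|.
\end{equation}

\emph{Step 2: second differences.} Let $\chi_i$ be the cut-offs of $E$. For $j\in\{1,S\}$, put
$$\chi:=\frac1j\sum_{i=1}^j\chi_i,\qquad\mathcal E_j:=\frac1{j^2}\sum_{i=1}^j\kappa_i,\qquad
W(s):=\frac1{s^2}\int_{|y|\le2}\big(s\,\chi(\gamma(y),y)-|f(y)|\big)^+dy.$$
Note that $\mathcal E_1\approx1$, $\mathcal E_j\gs S^{-2}$ and $W(s)\ls1/s$. The sets where the $\na\chi_i$ are nonzero are disjoint, so
$$\int|\Delta\chi|^2dx+\int\sup_{x'}|\na\chi|^2\,dy\ls\mathcal E_j,\qquad\int\sup_{x'}|D^2\chi|\,dy\ls j\,\mathcal E_j.$$
Compare $u_r$ with $u_r\pm s\chi$, add the two inequalities, and replace $u_r$ by $v$. The replacement costs at most $2|\{0<v\le CT\rho_0\}|\ls\rho_0$. With volumes taken in the cylinder, we get
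$$|\{v+s\chi\le0\}|+|\{v-s\chi\le0\}|-2|\{v\le0\}|\le2s^2\int|\Delta\chi|^2+C\rho_0.$$
Apply Lemma \ref{L:slice} in each slice, together with the elementary bound
$$\frac{\phi_0^2}{\phi_0+|f|}\ls\sum_{i\ge1}4^{-i}(2^i\phi_0-|f|)^+,$$
which follows by keeping the first $i$ with $2^i\phi_0\ge2|f|$. For $8^{-S}\le s\le1/T$ we have $\rho_0\ls s^2\mathcal E_j$, and we obtain
$$W(s)\ls T\mathcal E_j+\frac1T\sum_{i\ge1}W(2^is).$$
The terms with $2^is>1/T$ have sum $O(T)$, and there are $O(S)$ other terms. Take the supremum over $s$ and absorb these terms, using $S=o(T)$. Since $T\mathcal E_j\ge1$, this gives
\begin{equation}\label{W}
W(s)\ls T\mathcal E_j\qquad\text{for }8^{-S}\le s\le1/T.
\end{equation}
For $j=1$ the bound also holds when $s>1/T$, since $W(s)\ls1/s$.

\emph{Step 3: counting.} Let $j\le i\le S$ and $s:=C_0K4^{-i}/T\ge8^{-S}$, with $C_0$ large. Apply \eqref{near} with $\rho=2^{-i-2}$ at the points of a largest $2^{-i}$-separated subset of $E$. By \eqref{sep}, the corresponding balls in the $y$ plane are disjoint. Their total measure is $\gs4^{-i}\kappa_i$, and on them $\chi(\gamma(y),y)=1$ and $|f|\le s/2$. Hence $W(s)\gs\kappa_iT/K$, and \eqref{W} gives $\kappa_i\ls K\mathcal E_j$.

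With $j=1$ we get $\kappa_i\ls K$ for all $i\le S$, so that $\mathcal E_S\ls K/S$. With $j=i=S$ we then get $\kappa_S\ls K^2/S\le1/K\to0$.
\end{proof}

This completes the proof of Theorem \ref{T2}.

\section{Singular minimizers, and proof of Theorem \ref{T3}}\label{S:ex}

Let $n=k+l\ge5$, with $k\ge2$ and $l\ge1$, and write $x=(x',y)\in\R^k\times\R^l$. We construct a solution of $-\Delta^2u=\frac12\delta(u)$ in $B_1$ that is invariant under $O(k)\times O(l)$, and then show that it is a minimizer.

Three large constants $L$, $C_1$, $\Lambda$ are chosen in this order. Implicit constants may depend on $L$ and $C_1$, but not on $\Lambda$, and $o(1)$ refers to $\Lambda\to\infty$, uniformly in $t$. We write $\approx_n$ when the constants depend only on $n$. Functions of $t\ge0$ are regarded as functions of $x$ through $t=\log(1/|x|)$. Set
$$a(t):=\sqrt{\Lambda^2+t},\qquad A_0:=\Lambda\diag(lI_k,-kI_l),\qquad
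(b_-,b_+):=\begin{cases}(a,a)&\text{if }k\ge3,\\(\Lambda^2/a,\Lambda)&\text{if }k=2.\end{cases}$$

\subsection{A truncated problem}

Let $\mathcal M$ be the set of invariant nonnegative measures on $B_1\setminus\{0\}$ such that
\begin{equation}\label{class}
\mu(B_\rho(x))\le C_1\frac{\rho^{n-2}}{a(x)}\min\Big\{1,\frac{a(x)\rho}{\Lambda|x|}\Big\}\qquad\text{for }0<|x|<1,\ \rho\le\frac{|x|}2.
\end{equation}
It is convex, and compact for vague convergence. Given $\mu\in\mathcal M$, define $u$ by requiring that $\Delta u$ be the Green potential of $\mu$ in $B_1$, that $u-p_{A_0}$ be constant on $\p B_1$, and that $u(0)=0$.

By \eqref{class}, $\Delta u$ has norm $O(1/\Lambda)$ in every $L^q(B_1)$ with $q<\infty$, and in $C^{1/2}(\overline{B_1}\setminus B_{1/8})$. So $u\in W^{2,2}(B_1)$, and $u-p_{A_0}$ is $O(1/\Lambda)$ in $C^1(\overline{B_1})$ and in $C^2(\overline{B_1}\setminus B_{1/4})$. Likewise $u\in C^2(\overline{B_1}\setminus\{0\})$. By symmetry, $\na u(0)=0$ and the mean Hessian has the form $A(t)=\diag(\alpha I_k,-\beta I_l)$. It satisfies \eqref{ode}, and $A(0)=A_0+O(1/\Lambda)$.

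The function $u-p_{A_0}-\Phi*\mu$ is biharmonic and of size $O(1/\Lambda)$, and $\Phi*\Upsilon=\zeta D^2\Phi$. So, for $r\le\frac12$,
\begin{equation}\label{rep}
\begin{gathered}
u_r-p_{A(t)}=\int\Phi_*(\cdot,z)\,d\mu_r(z)+O(r/\Lambda),\quad\text{with the error in }C^2(B_1),\\
\Phi_*(x,z):=\Phi(x-z)-\Phi(z)+x\cdot\na\Phi(z)-\tfrac12\zeta(z)D^2\Phi(z)x\cdot x.
\end{gathered}
\end{equation}
For $|x|\le1$ and $|z|\ge2$, the kernel $\Phi_*$ and its first two derivatives in $x$ are $O(|z|^{1-n})$. Also $\mu_r(B_R)\ls R^{n-2}(1+\log R)^{1/2}/a(t)$ for $R\ge1$. Using \eqref{class} for $|z|\le2$, we find that $w(x):=u(x)-p_{A(x)}(x)$ satisfies
\begin{equation}\label{west}
|w|+|x||\na w|\ls\frac{|x|^2}a,\qquad|A'|\ls\frac1a,\qquad|D^2u-A|\ls\frac{1+\log(a/\Lambda)}a\ls1.
\end{equation}

Let $\tilde\alpha$ and $\tilde\beta$ be smooth truncations of $\alpha$ and $\beta$, given by fixed smooth functions of $(\alpha,t)$ and $(\beta,t)$. We choose them with values in $[a/(2L),2La]$ and $[b_-/(2L),2Lb_+]$, with $|\tilde\alpha'|+|\tilde\beta'|\ls1/a$, and equal to $\alpha$ and $\beta$ when
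\begin{equation}\label{range}
a/L\le\alpha\le La,\qquad b_-/L\le\beta\le Lb_+.
\end{equation}
Put $\tilde u:=\frac12(\tilde\alpha|x'|^2-\tilde\beta|y|^2)+w$.

Since $\tilde\alpha,\tilde\beta\gs\Lambda^2/a$, we have $w=o(1)(\tilde\alpha|x'|^2+\tilde\beta|y|^2)$. By \eqref{west}, on $\{\tilde u=0\}\setminus\{0\}$,
\begin{equation}\label{zero}
|x'|=(1+o(1))\sqrt{\tilde\beta/\tilde\alpha}\;|y|\gs\frac\Lambda a|x|,\qquad\p_{|x'|}\tilde u=(1+o(1))\,\tilde\alpha|x'|.
\end{equation}
So the zero set is a graph over the variables $(e,y)$, where $e:=x'/|x'|$, and
\begin{equation}\label{dens}
\delta(\tilde u)=(1+o(1))\,\tilde\alpha^{-1}|x'|^{k-2}\,de\,dy.
\end{equation}
A ball of radius $\rho$ around a point $x$ of the zero set, with $\rho\le|x|/2$, thus has mass at most $C_La^{-1}\rho^{n-2}\min\{1,\rho/|x'|\}$. Hence $\frac12\delta(\tilde u)\in\mathcal M$, for a suitable $C_1=C_1(L)$ and large $\Lambda$.

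The map $\mu\mapsto\frac12\delta(\tilde u)$ is continuous. Indeed, vague convergence in $\mathcal M$ implies convergence of $\tilde u$ in $C^1_{\rm loc}(B_1\setminus\{0\})$, and the zeros of $\tilde u$ there are regular. By the Schauder--Tychonoff theorem the map has a fixed point, which we keep from now on.

\subsection{Removing the truncation}

\begin{lemma}\label{L:trunc}
If $L$ and then $\Lambda$ are large, \eqref{range} holds for all $t\ge0$. Hence $\tilde u=u$ and $-\Delta^2u=\frac12\delta(u)$.
\end{lemma}

\begin{proof}
Suppose that \eqref{range} holds on $[0,t_1]$ with $L/2$ in place of $L$; this is true for small $t_1$. By continuity, it suffices to deduce that $\alpha\approx_na$ and $c\,b_-\le\beta\le Cb_+$ on $[0,t_1]$, with $c$ and $C$ depending only on $n$.

Since $|A'|\ls1/a=o(b_-)$, the truncation is inactive up to time $t_1+1$. So \eqref{Q} holds on $[0,t_1]$. It gives $|\frac d{dt}Q(A)|\ls a^{-2}$, and therefore
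\begin{equation}\label{Qex}
|Q(A)-kln\Lambda^2|\ls1+\log(a/\Lambda)\le a/\Lambda=o(\alpha^2).
\end{equation}
As $T\ge T(0)=o(1)$, we have $l\beta\le k\alpha+o(1)$. Hence $\alpha^2\approx_n|A|^2=Q(A)+T^2/2\approx_n\Lambda^2+T^2$. Moreover,
$$Q(A)=kl\alpha\beta-\tfrac12k(k-2)\alpha^2-\tfrac12l(l-2)\beta^2.$$
For $k\ge3$, this and \eqref{Qex} give $\beta\approx_n\alpha$. For $k=2$ we get instead $Q(A)\approx_n\alpha\beta$. In both cases \eqref{dens} yields $T'\approx_n1/\alpha\approx_n(\Lambda^2+T^2)^{-1/2}$. Integrating, we find $\alpha\approx_na$. This settles the case $k\ge3$.

Let $k=2$. The upper bound $\beta\le C\Lambda$ follows from \eqref{Qex}. For the lower bound we need $Q(A)\ge\Lambda^2$, so we must exclude a logarithmic decrease of $Q(A)$. Put $\sigma:=(\Lambda/a(t))^{1/2}$. We claim that
\begin{equation}\label{sign}
u_r-p_{A(t)}\ge-C\sigma^{1/8}/a-Cr/\Lambda\qquad\text{on }\supp\mu_r\cap\{\tfrac12\le|x|\le1\}.
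\end{equation}
By \eqref{west}, we may assume that $\sigma$ is small. Let $R:=\sigma^{-1/4}$. The region $|z|>R$ contributes $O(R^{-1/2}/a)$ to \eqref{rep}. On $B_R\cap\supp\mu_r$ we have $|z'|\ls\sigma|z|$, by \eqref{zero}. Let $\pi$ be the projection onto $\{0\}\times\R^l$. Since $\Phi$ is radially increasing, $\Phi(x-z)\ge\Phi(\pi x-\pi z)$. The other terms of $\Phi_*$ are smooth for $z\ne0$, so
$$\Phi_*(x,z)\ge\Phi_*(\pi x,\pi z)-C\sigma\big(|z|^{4-n}+|z|^{3-n}\big).$$
The last term contributes $O(\sigma R^2/a)$.

On $\R^l$, with $l=n-2$, the function $\Phi$ is a negative multiple of $|y|^{2-l}$. It is subharmonic, and harmonic away from $0$. Average $\Phi_*(\pi x,\pi z)$ over the rotations of $\pi z$, or equivalently of $\pi x$. The linear and quadratic terms disappear, and the mean of $\Phi(\pi x-\pi z)-\Phi(\pi z)$ is nonnegative. Since $\mu_r$ is invariant, \eqref{sign} follows.

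Inserting \eqref{sign} in \eqref{Q}, we get
$$Q(A(t))\ge Q(A(0))-C\int_0^\infty\Big(\frac1{a^2}\Big(\frac\Lambda a\Big)^{1/16}+e^{-t}\Big)dt\ge2ln\Lambda^2-C\ge\Lambda^2.$$
Hence $\beta\ge c\Lambda^2/a$, as required.
\end{proof}

\subsection{Minimality}

\begin{proof}[Proof of Theorem \ref{T3}]
We show that $J[u+\phi]\ge J[u]$ for all $\phi\in W^{2,2}\cap W^{1,2}_0(B_1)$. We may assume that $\phi$ is smooth in $\overline{B_1}$ and vanishes near $0$. Indeed, such functions are dense, since $n\ge5$. Moreover, with $\phi_\e:=\phi-\e(1-|x|^2)$, we have $J[u+\phi_\e]\to J[u+\phi]$ as $\e\downarrow0$. For all but countably many $\e$ the set $\{u+\phi_\e=0\}$ is negligible, and then $J$ is continuous at $u+\phi_\e$.

Let $\Xi:=\chi_{\{u+\phi>0\}}-\chi_{\{u>0\}}$. It vanishes outside $\mathcal D:=\{|u|\le|\phi|\}$. Since $\Delta u$ is the Green potential of $\frac12\delta(u)$,
$$J[u+\phi]-J[u]=\int|\Delta\phi|^2+\mathcal R,\qquad\mathcal R:=\int\Xi-\int\phi\,d\delta(u).$$

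Put $\varrho^2:=|x'|^2+(\beta/\alpha)|y|^2$ and $q:=\alpha|x'|^2/(\beta|y|^2)$. Let $\eta\in[0,1]$ be a smooth function of $q$, equal to $1$ for $\frac12\le q\le2$ and supported in $\mathcal N:=\{\frac14\le q\le4\}$. By \eqref{west}, $|u|\gs a\varrho^2$ where $\eta\ne1$, while $\p_eu\approx a\varrho\approx a|x'|$ in $\mathcal N$. The field $X:=\eta\,e/\p_eu$ therefore satisfies
$$X\cdot\na u=\eta,\qquad|X|\ls\frac1{a\varrho},\qquad|\dv X|\ls\frac1{a\varrho^2}.$$
Subtract the identity $\int_{\{u>0\}}\dv(\phi X)=-\int\phi\,d\delta(u)$ from $\int\dv\big(((u+\phi)^+-u^+)X\big)=0$. This gives
$$\mathcal R=\int\Xi\,\big(1-\eta-(u+\phi)\dv X-X\cdot\na\phi\big).$$
Where $\Xi\ne0$ we have $|u+\phi|\le|\phi|$. Hence
$$|\mathcal R|\ls\int\frac{\phi^2}{a^2\varrho^4}+\int_{\mathcal D\cap\mathcal N}\Big(\frac{|\phi|}{a\varrho^2}+\frac{|\p_e\phi|}{a\varrho}\Big).$$

Extend $\phi$ to $W^{2,2}(\R^n)$ with comparable norm, and set $a=\Lambda$ and $\varrho=|x|$ outside $B_1$. For fixed $(e,y)$, the set $\mathcal N$ is an interval in the variable $|x'|$. It lies in a segment of length $\approx\varrho$, on which $a$, $\varrho$ and $|x'|$ are comparable to constants. Since $\p_eu\approx a\varrho$, the part of this interval in $\mathcal D$ has length $\ls\sup|\phi|/(a\varrho)$. The one-dimensional Sobolev inequality on each segment then yields
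$$|\mathcal R|\ls\int_{\R^n}\frac1{a^2}\Big(\frac{\phi^2}{\varrho^4}+\frac{|\na\phi|^2}{\varrho^2}+|D^2\phi|^2\Big).$$

By \eqref{range}, $\varrho\gs|x'|+\Lambda|x|/a$. In particular $a^{-2}\varrho^{-2}\ls\Lambda^{-2}|x|^{-2}$. For the first term, consider a dyadic annulus $|x|\approx r$ and integrate first in two of the variables $x'$. On each such plane, the integral of $a^{-2}\varrho^{-4}$ over the annulus is $\ls\Lambda^{-2}r^{-2}$. On the same plane,
$$\sup\phi^2\ls r^{-2}\int\big(\phi^2+r^2|\na\phi|^2+r^4|D^2\phi|^2\big),$$
with the integral taken over a slightly larger annulus. Summing over annuli and using the Hardy and Rellich inequalities, valid since $n\ge5$, we obtain
$$|\mathcal R|\ls\frac1{\Lambda^2}\int_{\R^n}\Big(\frac{\phi^2}{|x|^4}+\frac{|\na\phi|^2}{|x|^2}+|D^2\phi|^2\Big)\ls\frac1{\Lambda^2}\|\phi\|_{W^{2,2}(B_1)}^2\ls\frac1{\Lambda^2}\int_{B_1}|\Delta\phi|^2.$$
So $u$ is a minimizer when $\Lambda$ is large.

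By \eqref{zero}, its only singular point is $0$. By \eqref{west} and \eqref{range}, $\sup_{B_r}|u|\approx r^2\sqrt{|\log r|}$ as $r\to0$. If $k\ge3$, then $\alpha\approx\beta$, so the tangent form has signature $(k,l)$, and by Theorem \ref{T1} it is $P_{k,l}$. If $k=2$, then $\beta/\alpha\to0$ and the tangent form is $P_2$.
\end{proof}

\end{document}
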